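\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\Dl}{\mathcal{D}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Hl}{\mathcal{H}}
\newcommand{\Ml}{\mathcal{M}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\BirMori}{BirMori}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
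\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Torsion in the abelianisations of the Cremona groups]
{The abelianisations of the Cremona groups contain elements of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every positive integer is the order of an element in the abelianisation of the complex Cremona group of any sufficiently large rank, which answers a question of Blanc, Schneider and Yasinsky.
\end{abstract}

\maketitle

\section{Introduction}

For a field $k$, the birational self-maps of $\p^n_k$ form the Cremona group $\Bir_k(\p^n)$; we drop the subscript when $k=\C$. By the Noether--Castelnuovo theorem, $\Bir(\p^2)$ is perfect. Over any perfect field, $\Bir_k(\p^2)$ is generated by involutions \cite{LS}, so its abelianisation is killed by $2$. For $k=\R$ it is an uncountable direct sum of groups of order $2$ \cite{Z18}. In higher rank, the abelianisation of $\Bir(\p^n)$ has elements of order $2$ if $n\geq3$ \cite{BLZ}. If $n\geq4$, it also has elements of infinite order \cite{LSh} and uncountably many elements of order $3$ \cite[Theorem C]{BSY}. The primes $2$ and $3$ come from conic bundles and from fibrations in Severi--Brauer surfaces.

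Blanc, Schneider and Yasinsky ask in \cite[\S1.1]{BSY} whether, given $m\geq4$, there is an $n$ such that the abelianisation of $\Bir(\p^n)$ has non-trivial $m$-torsion. The answer is yes for every $m$.

\begin{theorem}\label{thm:main}
Let $m\geq2$ be an integer and let $\ell$ be a prime with $\ell\equiv1\pmod{2m}$. For every $n\geq\ell+1$, the abelianisation of $\Bir(\p^n)$ contains a subgroup isomorphic to $\bigoplus_{\C}\Z/m\Z$. In particular, it contains uncountably many elements of order $m$.
\end{theorem}

Such a prime exists by Dirichlet's theorem, and the smallest one is bounded by a polynomial in $m$ by Linnik's theorem. For example, the orders $5$, $4$ and $7$ occur for $n\geq12$, $n\geq18$ and $n\geq30$, respectively. It is also asked in \cite{BSY} which orders occur for a fixed $n$; we do not determine this set.

The torsion classes are represented by Cremona transformations of finite order, and they are detected by the following quotient.

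\begin{theorem}\label{thm:quotient}
Let $\ell\geq5$ be a prime and let $n\geq\ell+1$. There is a surjective homomorphism
\[
\Bir(\p^n)\longrightarrow\bigoplus_{\C}\ \F_\ell^*/\{\pm1\}
\]
under which each summand is the image of a cyclic subgroup of order $\ell-1$.
\end{theorem}

\begin{corollary}\label{cor:retract}
If $m$ is odd, then for all sufficiently large $n$ the group $\Bir(\p^n)$ is a semidirect product $N\rtimes\Z/m\Z$.
\end{corollary}

The $3$-torsion in \cite{BSY} is read off from the list of Sarkisov links and relations between Severi--Brauer surfaces. We use Severi--Brauer varieties of dimension $\ell-1$, and we replace such a list by an invariant. Given a resolution $F\leftarrow Y\to F'$ of a birational map, the exceptional divisors of the two morphisms provide, under a suitable hypothesis, two bases of a Galois eigenspace in the geometric Picard group of $Y$. The determinant of the change of basis is a unit of the $\ell$-th cyclotomic ring, well defined up to roots of unity. On its own, it gives the following analogue of a result on Severi--Brauer surfaces with a point of degree $6$ \cite[Theorem D]{BSY}.

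\begin{theorem}\label{thm:SB}
Let $F$ be the Severi--Brauer variety of a cyclic algebra of prime degree $\ell\geq5$ over a field $K$ of characteristic zero. There is a surjective homomorphism $\Bir_K(F)\to\Z^{(\ell-3)/2}$ which is trivial on $\Aut_K(F)$. In particular, $\Bir_K(F)$ is not generated by automorphisms and elements of finite order.
\end{theorem}

Comparing Picard lattices through exceptional divisors is classical \cite{Manin}. Our determinant is modelled on Whitehead and Reidemeister torsion \cite{Milnor}, and we evaluate it on monomial maps like those by which Amitsur compares the Severi--Brauer varieties of the powers of a cyclic algebra \cite{Amitsur}. It differs from the invariant of \cite{LSh}, which counts exceptional divisors, and from the determinant of \cite{Kurz}, which is non-trivial on automorphisms.

To pass from one fibration to the Cremona group, we define a homomorphism on Sarkisov links and check it on elementary relations. This technique is used for surfaces in \cite{LZ,Zam} and in any dimension in \cite{BLZ}. Also taken from \cite{BLZ,BSY} is the idea of deducing from Birkar's boundedness theorem \cite{Birkar} that objects of large covering genus or gonality only take part in relations preserving the fibration.

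\section{Sarkisov links and bounded fibrations}\label{sec:links}

In this section we recall the relations in the Sarkisov program and study those that involve a given Mori fibre space.

All fields have characteristic zero, and $\ell\geq5$ is a fixed prime. Varieties are geometrically integral, but prime divisors on them need not be. For a variety $Y$ over a field $K$, we write $\bar Y$ for its base change to an algebraic closure $\bar K$. A \emph{resolution} of a projective variety $F$ is a birational morphism $Y\to F$ with $Y$ smooth and projective. We call $F$ \emph{rationally connected} if $\bar Y$ is. In that case $H^i(Y,\Ol_Y)=0$ for $i>0$, and $\Pic(\bar Y)$ is free of finite rank. Terminal Fano varieties are rationally connected \cite{Zhang}. For the minimal model program (MMP) we use the terminology of \cite{KM,BCHM}.

\subsection{Rank $r$ fibrations, links and relations}

\begin{definition}[{\cite[Definition 3.1]{BLZ}}]\label{def:rank}
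A surjective morphism $T\to S$ with connected fibres between normal projective complex varieties is a \emph{rank $r$ fibration}, written $T/S$, if:
\begin{enumerate}
\item\label{rank:1} $\dim T>\dim S$, $\rho(T/S)=r$, $T$ is a Mori dream space over $S$, and $-K_T$ is big over $S$;
\item\label{rank:2} $T$ is $\Q$-factorial and terminal, and so is the output of any $D$-MMP from $T$ over $S$, for any divisor $D$;
\item\label{rank:3} $(S,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$.
\end{enumerate}
\end{definition}

The rank $1$ fibrations are the terminal Mori fibre spaces, which we simply call Mori fibre spaces. An isomorphism between two of them is required to descend to an isomorphism of the bases. A birational map between two of them is \emph{square} if it descends to a birational map of the bases.

We say that $T/S$ \emph{dominates} a Mori fibre space $X/B$ if we are given a morphism $B\to S$ with connected fibres and a birational contraction $T\rat X$ over $S$. Up to isomorphism, a rank $2$ fibration dominates exactly two Mori fibre spaces, and the induced birational map between them is a \emph{Sarkisov link}. The Mori fibre spaces dominated by a rank $3$ fibration form a finite cycle in which the induced maps $\varphi_i$ between neighbours are links. The equality $\varphi_t\cdots\varphi_1=\id$ is an \emph{elementary relation}. The \emph{trivial relations} are those of the form $\alpha\beta=\alpha'$, $\varphi^{-1}=\varphi'$ and $\alpha\varphi\beta=\varphi'$, where $\alpha,\alpha',\beta$ are isomorphisms and $\varphi,\varphi'$ are links.

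Let $\BirMori(\p^n)$ be the groupoid whose objects are the rational Mori fibre spaces of dimension $n$ and whose morphisms are all birational maps between their total spaces. The group $\Bir(\p^n)$ is the automorphism group of one of its objects. The next theorem builds on \cite{HM,Kal}.

\begin{theorem}[{\cite[Theorem 4.28]{BLZ}}]\label{thm:sarkisov}
The links and the isomorphisms of Mori fibre spaces generate $\BirMori(\p^n)$, and the trivial and elementary relations generate all relations between them.
\end{theorem}

A relative Sarkisov program is established in \cite{Liu}. As we need links in the above sense, we deduce the version that we use from \cite{HM}.

\begin{proposition}\label{prop:relative}
Let $f\colon X/B\rat X'/B'$ be a morphism of $\BirMori(\p^n)$. Suppose that there are surjective morphisms from $B$ and $B'$ to a projective variety $W$ such that $f$ is a map over $W$. Then $f$ is a composition of isomorphisms and of links coming from rank $2$ fibrations $T/S$ with $\dim S\geq\dim W$.
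\end{proposition}

\begin{proof}
Let $p\colon Z\to X$ be a resolution such that $fp$ is a morphism. Let $H$ be the pull-back to $Z$ of a very ample divisor on $W$, and put $\Phi=(2n+1)H$. Let $\partial\subset N^1(Z)_\R$ be the set of classes $\Theta$ such that $\Theta-\Phi$ is ample and $K_Z+\Theta$ is pseudo-effective but not big.

Write $\pi\colon X\to B$. Choose an ample divisor $C$ on $B$ such that $\pi^*C-K_X$ is ample, and a $p$-exceptional divisor $E$ such that $-E$ is $p$-ample. For small $\varepsilon>0$, put
\[
\Theta_0=\Phi+p^*(\pi^*C-K_X)-\varepsilon E.
\]
Since $X$ is terminal, $K_Z+\Theta_0$ is the pull-back of an ample divisor on $B$ plus a positive combination of all $p$-exceptional prime divisors. So $\Theta_0\in\partial$. For $\Theta$ near $\Theta_0$, the ample model of $K_Z+\Theta$ is $B$ if $\Theta\in\partial$, and it is $X$ if $K_Z+\Theta$ is big. We define $\Theta_1\in\partial$ in the same way from $X'/B'$.

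The divisor $K_Z+\Phi$ is not pseudo-effective, so each ray from $\Phi$ in an ample direction meets $\partial$ exactly once. A plane through $\Phi,\Theta_0,\Theta_1$ therefore contains an arc of $\partial$ joining $\Theta_0$ to $\Theta_1$. We move this plane slightly into general rational position, and we move the arc with it. Representing ample classes by general divisors, we can apply \cite[Theorem 3.3, Corollary 3.4 and Theorem 3.7]{HM}, which give the following description. The arc is a rational polygonal path whose edges correspond to Mori fibre spaces, the first being $X/B$ and the last $X'/B'$. Let $\Theta$ be a vertex at which the Mori fibre space changes, and let $S$ be the ample model of $K_Z+\Theta$. Then both Mori fibre spaces are dominated by some $T\to S$, where $T$ is $\Q$-factorial, $\rho(T/S)=2$, the map $Z\rat T$ is a $(K_Z+\Theta)$-non-positive birational contraction, and $K_T+\Theta_T$ is the pull-back of an ample $\Q$-divisor on $S$.

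Let us check that $T/S$ is a rank $2$ fibration. The pair $(T,\Theta_T)$ is klt and $\Theta_T$ is big. So conditions (\ref{rank:1}) and (\ref{rank:3}) of Definition~\ref{def:rank} follow from \cite[Corollary 1.3.2]{BCHM} and \cite[Theorem 0.2]{Ambro}. Let $T\rat T'$ be a birational contraction over $S$ onto a $\Q$-factorial projective variety, and let $D$ be the strict transform on $Z$ of a general very ample divisor on $T'$. For small $\varepsilon>0$, the class $\Theta+\varepsilon D$ is ample and $T'$ is the ample model of $K_Z+\Theta+\varepsilon D$. Hence $T'$ is obtained by steps of a $K_Z$-MMP \cite[Lemma 3.6]{HM}, and so it is terminal. This gives (\ref{rank:2}).

Finally, $K_Z+\Theta-\Phi$ is pseudo-effective over $W$, so it has a minimal model over $W$ \cite{BCHM}. Negative extremal rays have length at most $2n$. Thus, on this model, the divisor becomes nef, hence semiample, after adding $2nH$. It follows that $K_Z+\Theta-H$ is $\Q$-linearly equivalent to an effective divisor, and $\dim S=\kappa(K_Z+\Theta)\geq\kappa(H)=\dim W$.
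\end{proof}

\subsection{Mori fibre spaces of type $\ell$}

The \emph{index} of a smooth projective variety is the greatest common divisor of the degrees of its closed points. It is a birational invariant.

\begin{definition}
A Mori fibre space $X/B$ is \emph{of type $\ell$} if its generic fibre has dimension $\ell-1$ and has a resolution whose index over $\C(B)$ is divisible by $\ell$.
\end{definition}

This holds if the generic fibre is a non-trivial Severi--Brauer variety of dimension $\ell-1$. The next lemma rests on a standard use of the Riemann--Roch theorem, see for instance \cite{ELW}.

\begin{lemma}\label{lem:index}
Let $\pi\colon Y\to Y'$ be a surjective morphism of smooth projective varieties over a field, with $0<\dim Y'<\dim Y=\ell-1$. If $Y'$ and the generic fibre of $\pi$ are rationally connected, then the index of $Y$ is prime to $\ell$.
\end{lemma}

\begin{proof}
On a smooth projective rationally connected variety of dimension $e$, the top Todd class has degree $1$. It is a polynomial in the Chern classes whose denominators involve only primes $\leq e+1$. So, if $e\leq\ell-2$, there is a closed point of degree prime to $\ell$. Choose such a point $y$ on $Y'$ and such a point $z$ on the generic fibre, and let $Z\subset Y$ be the closure of $z$. By the projection formula, the zero-cycle class $[Z]\cdot\pi^*[y]$ has degree $\deg(z)\deg(y)$.
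\end{proof}

\begin{lemma}\label{lem:square}
Let $T/S$ be a rank $r$ fibration dominating Mori fibre spaces $X/B$ and $X'/B'$. If $X/B$ is of type $\ell$ and $\dim S\geq\dim B$, then $X'/B'$ is of type $\ell$ and the induced map $X\rat X'$ is square.
\end{lemma}

\begin{proof}
The morphism $B\to S$ is birational. Put $K=\C(S)$. The generic fibre $X'_K$ is birational to $X_K$, so it is rationally connected, and so is its image $B'_K$. The generic fibre of $X'_K\to B'_K$ is a terminal Fano variety of positive dimension. Lemma~\ref{lem:index}, applied to resolutions of $X'_K$ and $B'_K$, shows that $\dim B'_K=0$. So $B'\to S$ is birational too, and both claims follow.
\end{proof}

\subsection{Fibrations over a smaller base}

We now turn to the case $\dim S<\dim B$. The \emph{covering genus} of a complex variety $V$ of positive dimension is the smallest genus of a family of smooth connected projective curves whose total space has a dominant generically finite rational map to $V$. It depends only on the field $\C(V)$, and it does not increase on passing to a subfield of finite index.

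\begin{lemma}\label{lem:family}
Let $\Hl$ be a scheme of finite type over $\C$, let $\Dl\subset\Fl\subset\p^\nu_\Hl$ be closed subschemes, and let $q\geq2$. Call a point $x\in\Hl$, not necessarily closed, \emph{good} if $\Fl_x$ is a normal rationally connected variety not contained in $\Dl$. There is a quasi-finite morphism $\Hl'\to\Hl$ such that every good point has a preimage $x'$ for which $\Fl_{x'}$ has a resolution $Y$ with the following properties.
\begin{enumerate}
\item\label{family:1} The absolute Galois group of the residue field of $x'$ acts trivially on $\Pic(\bar Y)$.
\item\label{family:2} If $(\bar\Fl_{x'},\Delta)$ is a klt pair such that $\Delta$ is supported on $\Dl$ and $q(K_{\bar\Fl_{x'}}+\Delta)$ is Cartier, then every divisor of discrepancy $\leq0$ for this pair appears on $\bar Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Noetherian induction, it is enough to treat a dense open subset of an integral scheme $\Hl$ in which the good points are dense. The generic fibre of $\Fl$ is then a normal variety not contained in $\Dl$. Choose a resolution $Y_1$ of it and a reduced simple normal crossing divisor $\Sigma$ on $Y_1$ containing the exceptional locus and the preimage of $\Dl$. By \cite[Proposition 2.36]{KM}, after a finite field extension there is a log resolution $Y$ of $(Y_1,(1-\frac1q)\Sigma)$ on which the components of the crepant boundary with positive coefficient are pairwise disjoint. These data spread out over a variety $\Hl'$ \'etale over $\Hl$, in such a way that they have the same properties on every fibre.

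One fibre of the smooth family $Y$ is rationally connected, so all of them are. Their geometric Picard groups thus agree with their second cohomology groups and are identified by specialisation. We replace $\Hl'$ by a variety \'etale over it, over which generators of the Picard group of the geometric generic fibre are defined. This gives (\ref{family:1}).

For $\Delta$ as in (\ref{family:2}), the crepant boundary on the corresponding fibre of $Y_1$ is supported on $\Sigma$, and its coefficients lie in $\frac1q\Z$ and are less than $1$. So it is at most $(1-\frac1q)\Sigma$. By the choice of $Y$ and \cite[Corollary 2.31]{KM}, every divisor that is exceptional over the fibre of $Y$ has positive discrepancy.
\end{proof}

\begin{proposition}\label{prop:bounded}
For each $n$ there is an integer $\gamma(n)\geq1$ with the following property. Let $T/S$ be a rank $r$ fibration of dimension $n$ dominating a Mori fibre space $X/B$ with $\dim S<\dim B$. Let $K=\C(B)$ and let $F$ be the generic fibre of $X/B$. Then there are a field $K\subset M\subset\bar K$ and a resolution $Y$ of $F_M$ such that:
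\begin{enumerate}
\item\label{bounded:1} every finite extension of $K$ contained in $M$ has covering genus $\leq\gamma(n)$;
\item\label{bounded:2} $\Gal(\bar K/M)$ acts trivially on $\Pic(\bar Y)$;
\item\label{bounded:3} if the valuation of a prime divisor on $T$ is trivial on $K$, then each of its extensions to $\bar K(F)$ is given by a prime divisor on $\bar Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Here \emph{bounded} means bounded in terms of $n$. We use two results of Birkar \cite[Theorem 1.1 and Corollary 1.2]{Birkar}. In each dimension, the terminal varieties with nef and big anticanonical divisor form a bounded family. For fixed $\epsilon>0$, so do the projective varieties $V$ with a big boundary $\Delta$ such that $(V,\Delta)$ is $\epsilon$-lc and $K_V+\Delta\sim_\Q0$.

Let $k\subset\bar K$ be the algebraic closure of $\C(S)$. Let $T_k,X_k,B_k$ be the geometric generic fibres over $S$, and put $e=\dim X_k\geq2$. We regard them as complex varieties by means of a field isomorphism $k\simeq\C$.

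\smallskip
\textbf{(a)} \emph{A boundary on $X_k$.}
A $(-K_T)$-MMP over $S$ contracts no divisor, because such a divisor would have negative discrepancy over the output, which is terminal. So we may assume that $-K_{T_k}$ is nef and big. By Birkar's theorem and effective base point freeness \cite{Kollar}, there is an integer $q\geq2$, depending only on $n$, such that $|-qK_{T_k}|$ is base point free. Let $D_T$ be a general member and let $D$ be its strict transform on $X_k$. Since $T_k\rat X_k$ is a birational contraction, we have $qK_{X_k}+D\sim0$, and the pairs $(T_k,\frac1qD_T)$ and $(X_k,\frac1qD)$ have the same discrepancies. In particular, $(X_k,\frac1qD)$ is $\frac12$-lc, and every prime divisor on $T_k$ has discrepancy $\leq0$ for this pair.

\smallskip
\textbf{(b)} \emph{Degrees.}
The divisor $D$ is big, so by Birkar's theorem $X_k$ has a very ample divisor $A$ with $A^e$ bounded. Adjunction on a general curve section gives
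\[
D\cdot A^{e-1}=-qK_{X_k}\cdot A^{e-1}\leq q\bigl((e-1)A^e+2\bigr).
\]
Let $P$ be the pull-back of $D_T$ to a common resolution of $T_k$ and $X_k$. It is nef and $P^e\geq1$. The Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} give
\[
P^{e-1}\cdot A\leq(P\cdot A^{e-1})^{e-1}=(D\cdot A^{e-1})^{e-1}.
\]
By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $cP-A$ is big as soon as $c>e\,P^{e-1}\cdot A$. Hence $-cqK_{X_k}-A$ is big for some bounded $c$. A general fibre $G$ of $X_k\to B_k$ is a terminal Fano variety, and we obtain
\[
(A|_G)^{\dim G}\leq(-cqK_G)^{\dim G}.
\]
The right hand side is bounded, again by Birkar's theorem.

\smallskip
\textbf{(c)} \emph{A Hilbert scheme.}
By (b), the varieties $X_k$, $D$ and $G$ have bounded degree in a projective space $\p^\nu$, where $\nu$ depends only on $n$. So their Hilbert polynomials belong to a finite set. Let $\Ml$ be the scheme of finite type parametrising the pairs $D\subset X_k\subset\p^\nu$ with these Hilbert polynomials. Let $\Hl\to\Ml$ be the relative Hilbert scheme of subschemes of $X_k$ with one of the possible Hilbert polynomials of $G$. Let $\Fl$ be the universal subscheme over $\Hl$, and $\Dl$ its intersection with the universal $D$. Lemma~\ref{lem:family} yields $\Hl'\to\Hl$. All of this depends only on $n$.

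The irreducible components of the closed fibres of $\Hl'\to\Ml$ are birational to varieties of bounded degree. Taking linear curve sections, we see that those of positive dimension have covering genus at most some constant $\gamma(n)$.

Let $o\in\Ml$ be the closed point given by $(X_k,D)$. Sending a point to its fibre defines an injective morphism from a smooth dense open subset of $B_k$ to $\Hl_o$. The conormal sheaf of $G$ in $X_k$ is free of rank $\dim B_k$, so the tangent space of $\Hl_o$ at $[G]$ has dimension $\dim B_k$. This morphism is therefore an open immersion. The generic point of $B_k$ thus becomes a generic point $x$ of $\Hl_o$, with residue field $Kk$ and with $\Fl_x=F_{Kk}$. It is a good point.

\smallskip
\textbf{(d)} \emph{Conclusion.}
Let $x'$ and $Y$ be as in Lemma~\ref{lem:family}, and let $M\subset\bar K$ be the residue field of $x'$, a finite extension of $Kk$. Then (\ref{bounded:2}) holds, and (\ref{bounded:3}) follows from (a) and Lemma~\ref{lem:family}(\ref{family:2}). As $\Hl'\to\Hl$ is quasi-finite, $x'$ is a generic point of $\Hl'_o$. So $M$, which has transcendence degree $\dim B-\dim S>0$ over $k$, has covering genus $\leq\gamma(n)$ over $k$.

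Let $L\subset M$ be a finite extension of $K$. Then $Lk$ has covering genus $\leq\gamma(n)$ over $k$. A family of curves realising this bound is defined over a finite extension of $\C(S)$, so it spreads out to a family of complex curves covering a model of $L$. This proves (\ref{bounded:1}).
\end{proof}

\section{The determinant $\delta$, and a quotient of $\Bir(\p^n)$}

\subsection{The determinant}

Let $R=\Z[\zeta]$ be the $\ell$-th cyclotomic ring and let $\mu=\{\pm\zeta^i\}$ be its group of roots of unity. Put $\Lambda=\F_\ell^*/\{\pm1\}$, a cyclic group of order $(\ell-1)/2$. Reduction modulo $1-\zeta$ gives a homomorphism $R^*/\mu\to\Lambda$ which is invariant under the automorphisms of $R$.

Let $L/K$ be a cyclic extension of degree $\ell$, and let $\chi\colon\Gal(\bar K/K)\to R^*$ be a character with kernel $\Gal(\bar K/L)$. In this subsection $F$, $F'$ and $F''$ are normal projective rationally connected varieties over $K$. For a resolution $Y$ of $F$, we put
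\[
P_\chi(Y)=\{v\in\Pic(\bar Y)\otimes_\Z R\mid\tau v=\chi(\tau)v\text{ for all }\tau\in\Gal(\bar K/K)\},
\]
where the Galois group acts on the first factor.

A prime divisor $E$ on a normal model of $F$ is an \emph{$L$-divisor} if $L$ embeds over $K$ into its function field. Equivalently, $\chi$ is trivial on the stabiliser $H$ of a geometric component $E_0$ of $E$. In that case, the $\chi$-eigenvectors among the $R$-linear combinations of the geometric components are the multiples of
\[
v_E=\sum_{\tau\in\Gal(\bar K/K)/H}\chi(\tau)^{-1}\,\tau E_0 .
\]
Another choice of $E_0$ multiplies $v_E$ by a power of $\zeta$. If $E$ is not an $L$-divisor, the only such eigenvector is $0$.

Let $\mathcal B(Y/F)$ be the family of classes $v_E\in P_\chi(Y)$, where $E$ runs through the $L$-divisors on $Y$ that are exceptional over $F$. It is linearly independent, because the exceptional divisors of $\bar Y\to\bar F$ are linearly independent in $\Pic(\bar Y)$.

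\begin{definition}
The variety $F$ is \emph{$L$-neutral} if $\mathcal B(Y/F)$ is a basis of the $R$-module $P_\chi(Y)$. Let $f\colon F\rat F'$ be a birational map between $L$-neutral varieties, and let $Y$ be a common resolution of $F$ and $F'$ compatible with $f$. We define
\[
\delta_\chi(f)\in R^*/\mu
\]
to be the determinant of $\mathcal B(Y/F')$ in the basis $\mathcal B(Y/F)$. Its image in $\Lambda$ is denoted by $\bar\delta_L(f)$.
\end{definition}

Modulo $\mu$, the determinant depends neither on the ordering of the bases nor on the choice of the $v_E$. Two choices of $\chi$ differ by an automorphism of $R$, so $L$-neutrality and $\bar\delta_L$ do not depend on $\chi$. In particular, they are preserved when the whole situation is transported along an isomorphism of ground fields.

\begin{lemma}\label{lem:delta}
Neither $L$-neutrality nor $\delta_\chi(f)$ depends on $Y$. Moreover:
\begin{enumerate}
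\item\label{delta:1} $\delta_\chi(f'f)=\delta_\chi(f')\delta_\chi(f)$ for birational maps $f\colon F\rat F'$ and $f'\colon F'\rat F''$ between $L$-neutral varieties.
\item\label{delta:2} If $F$ and $F'$ are $L$-neutral and neither $f$ nor $f^{-1}$ contracts an $L$-divisor, then $\delta_\chi(f)=1$.
\item\label{delta:3} Let $f\colon F\rat F'$ be any birational map. For all but finitely many $L\subset\bar K$, the varieties $F$ and $F'$ are $L$-neutral and $\bar\delta_L(f)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y'\to Y$ be a resolution. As a Galois module, $\Pic(\bar Y')$ is the direct sum of $\Pic(\bar Y)$ and the free group on the exceptional divisors. So the push-forward $P_\chi(Y')\to P_\chi(Y)$ is surjective, and $\mathcal B(Y'/Y)$ is a basis of its kernel. This basis is part of both $\mathcal B(Y'/F)$ and $\mathcal B(Y'/F')$, and the remaining members of these families are mapped to $\mathcal B(Y/F)$ and $\mathcal B(Y/F')$. This proves the independence of $Y$.

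We get (\ref{delta:1}) by computing on a common resolution of the three varieties. In (\ref{delta:2}) the two bases coincide. For (\ref{delta:3}), let $Y$ be a common resolution. The Galois action on $\Pic(\bar Y)$ becomes trivial over a finite extension of $K$, and $P_\chi(Y)=0$ unless $L$ is contained in this extension.
\end{proof}

\begin{lemma}\label{lem:neutral}
Let $K\subset M\subset\bar K$ be a field not containing $L$, and let $Y$ be a resolution of $F_M$ such that $\Gal(\bar K/M)$ acts trivially on $\Pic(\bar Y)$. Then $F$ is $L$-neutral. Moreover, there is no $L$-divisor, exceptional over $F$, all of whose geometric components appear on $\bar Y$.
\end{lemma}

\begin{proof}
The restriction of $\chi$ to $\Gal(\bar K/M)$ is non-trivial, so it has no non-zero eigenvector in the free $R$-module $\Pic(\bar Y)\otimes R$. An $L$-divisor $E$ as in the second claim would give such an eigenvector $v_E$, so it does not exist.

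Let $Y_0$ be a resolution of $F$ over $K$, and let $Z$ be a common resolution of $(Y_0)_M$ and $Y$. Take $v\in P_\chi(Y_0)$ and let $w$ be its pull-back to $\bar Z$. By the above, the push-forward of $w$ to $\bar Y$ is zero. So $w$ is a combination of divisors that are exceptional over $\bar Y$, and hence over $\bar F$. Pushing forward to $\bar Y_0$, we find that $v$ is an $R$-linear combination of exceptional divisors of $\bar Y_0\to\bar F$. These are linearly independent and $v$ is an eigenvector, so $v$ lies in the span of $\mathcal B(Y_0/F)$.
\end{proof}

\subsection{Monomial maps of Severi--Brauer varieties}\label{subsec:SB}

Let $\sigma$ be a generator of $\Gal(L/K)$, choose $\chi$ with $\chi(\sigma)=\zeta$, and let $b\in K^*$. We let $\sigma$ act semilinearly on $\p^{\ell-1}_L$ by
\[
y_0\mapsto y_1\mapsto\cdots\mapsto y_{\ell-1}\mapsto by_0 .
\]
The quotient $F=F(L,\sigma,b)$ is the Severi--Brauer variety of the cyclic algebra $(L/K,\sigma,b)$, or of its opposite, according to conventions \cite{GS}. The Galois action on $\Pic(\bar F)=\Z$ is trivial, so $F$ is $L'$-neutral for every cyclic extension $L'/K$ of degree $\ell$.

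The hyperplanes $D_i=\{y_i=0\}$, $i\in\Z/\ell\Z$, are the geometric components of a prime divisor $D\subset F$, which is an $L'$-divisor only for $L'=L$. Put $U=F\setminus D$, $x_i=y_{i+1}/y_i$ for $0\leq i\leq\ell-2$, and $x_{\ell-1}=by_0/y_{\ell-1}$. Then
\[
L[U]=L[x_0,\dots,x_{\ell-1}]/(x_0\cdots x_{\ell-1}-b),\qquad\sigma(x_i)=x_{i+1}.
\]
So $U$ is the variety given by the norm equation $N_{L/K}(x)=b$. The element
\[
\xi=\sum_{i\in\Z/\ell\Z}x_i\otimes\zeta^{-i}\ \in\ (L[U]^*/L^*)\otimes_\Z R
\]
satisfies $\sigma\xi=\zeta\xi$. Since $\dv(x_i)=D_{i+1}-D_i$, its divisor on $F$ is
\[
\dv_F(\xi)=(\zeta-1)\sum_i\zeta^{-i}D_i=(\zeta-1)v_D .
\]

\begin{lemma}\label{lem:compute}
Let $f\colon F\rat F'$ be a birational map to a Severi--Brauer variety over $K$ which identifies $U$ with the complement of an $L$-divisor $D'$. Write $\dv_{F'}(\xi)=c\,v_{D'}$ with $c\in R$. Then $\delta_\chi(f)=c/(\zeta-1)$.
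\end{lemma}

\begin{proof}
Choose a common resolution $Y$ which is an isomorphism over $U$. If $D$ and $D'$ have the same strict transform on $Y$, then both sides are trivial modulo $\mu$. Otherwise, let $E_1,\dots,E_t$ be the remaining $L$-divisors in $Y\setminus U$. Then
\[
\mathcal B(Y/F)=(v_{D'},v_{E_1},\dots,v_{E_t}),\qquad
\mathcal B(Y/F')=(v_D,v_{E_1},\dots,v_{E_t}).
\]
The divisor of $\xi$ on $Y$ is a $\chi$-eigenvector supported on $Y\setminus U$. It gives a relation
\[
(\zeta-1)v_D+c\,v_{D'}+c_1v_{E_1}+\dots+c_tv_{E_t}=0
\]
in $P_\chi(Y)$, so the determinant is $-c/(\zeta-1)$.
\end{proof}

Now let $\lambda$ be a positive integer whose class generates $\F_\ell^*$. Suppose that $g$ is an automorphism of the field $L$ such that
\begin{equation}\label{eq:g}
g(K)=K,\qquad g(b)=b,\qquad g^{\ell-1}=\id,\qquad g\sigma g^{-1}=\sigma^\lambda .
\end{equation}
We extend $g$ to an automorphism $h$ of the ring $L[U]$ by putting $h(x_i)=x_{\lambda i}$. Then $h^{\ell-1}=\id$ and $h\sigma h^{-1}=\sigma^\lambda$. So $h$ preserves the ring of invariants $K[U]$, and it defines a birational self-map $f_h$ of the scheme $F$ with $f_h^*=h$. Twisting the structure morphism of the target by $g|_K$, we regard $f_h$ as a birational map $F\rat F'$ between Severi--Brauer varieties over $K$.

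\begin{lemma}\label{lem:value}
The element $\bar\delta_L(f_h)$ is the class of $\lambda$, which generates $\Lambda$. For every other cyclic extension $L'/K$ of degree $\ell$, we have $\bar\delta_{L'}(f_h)=1$.
\end{lemma}

\begin{proof}
The function $x_{\lambda j}$ on the source corresponds to the function $x_j$ on the target. Writing $D'_j$ for the coordinate hyperplanes of the target, we get
\[
\dv_{F'}(\xi)=\sum_j\zeta^{-\lambda j}(D'_{j+1}-D'_j)
=(\zeta^\lambda-1)\sum_j\zeta^{-\lambda j}D'_j .
\]
The last sum is a $\chi$-eigenvector in which $D'_0$ has coefficient $1$, so it is $v_{D'}$. By Lemma~\ref{lem:compute},
\[
\delta_\chi(f_h)=\frac{\zeta^\lambda-1}{\zeta-1}=1+\zeta+\dots+\zeta^{\lambda-1}\equiv\lambda\pmod{1-\zeta}.
\]
The second claim follows from Lemma~\ref{lem:delta}(\ref{delta:2}), since neither $D$ nor $D'$ is an $L'$-divisor.
\end{proof}

\subsection{A homomorphism on $\BirMori(\p^n)$}

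From now on we fix $n\geq\ell+1$ and put $d=n-\ell+1\geq2$. This is the dimension of the base of any object of type $\ell$ in $\BirMori(\p^n)$.

\begin{definition}
Let $K$ be the function field of a complex variety of dimension $d$. An extension $L/K$ is \emph{large} if it is cyclic of degree $\ell$ and the covering genus of $L$ exceeds the constant $\gamma(n)$ of Proposition~\ref{prop:bounded}. We denote by $I$ the set of isomorphism classes over $\C$ of such pairs $K\subset L$, and by $\iota_L\colon\Lambda\to\bigoplus_I\Lambda$ the inclusion of the summand given by $K\subset L$.
\end{definition}

A square map $f\colon X/B\rat X'/B'$ identifies $\C(B')$ with $K=\C(B)$, and it induces a birational map over $K$ between the generic fibres. If both generic fibres are $L$-neutral, this defines $\bar\delta_L(f)$.

\begin{proposition}\label{prop:Psi}
There is a homomorphism of groupoids
\[
\Psi\colon\BirMori(\p^n)\longrightarrow\bigoplus_I\Lambda
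\]
with the following property. Let $X/B$ and $X'/B'$ be objects of type $\ell$ whose generic fibres are Severi--Brauer varieties, and let $B\to W$ and $B'\to W$ be birational morphisms to a projective variety. For every birational map $f\colon X\rat X'$ over $W$, we have
\[
\Psi(f)=\prod_{L}\iota_L\bigl(\bar\delta_L(f)\bigr),
\]
where $L$ runs through the large extensions of $\C(B)$, up to isomorphism over $\C(B)$.
\end{proposition}

\begin{proof}
Call a morphism of $\BirMori(\p^n)$ \emph{admissible} if it is a square map between objects of type $\ell$.

\smallskip
\textbf{(a)} \emph{A homomorphism on admissible maps.}
Consider the groupoid whose objects are the pairs $(X/B,L)$, with $X/B$ of type $\ell$ and $L$ a large extension of $\C(B)$ up to isomorphism over $\C(B)$. Its morphisms are the admissible maps that carry one extension to the other. Call a pair \emph{neutral} if the generic fibre of $X/B$ is $L$-neutral. By Lemma~\ref{lem:delta}(\ref{delta:1}), $\bar\delta$ is a homomorphism to $\Lambda$ from the full subgroupoid of neutral pairs.

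We extend it to the whole groupoid. On a connected component without neutral pairs, we take it to be trivial. In any other component, we choose for each object $o$ a morphism $t_o$ from $o$ to a neutral pair, with $t_o=\id$ if $o$ is neutral. We then assign to $f\colon o\to o'$ the value of $\bar\delta$ on $t_{o'}ft_o^{-1}$. Keeping the notation $\bar\delta_L(f)$ for the extension, we put
\[
\psi(f)=\prod_L\iota_L\bigl(\bar\delta_L(f)\bigr)
\]
for every admissible $f$. The product is finite by Lemma~\ref{lem:delta}(\ref{delta:3}). An admissible map induces a bijection between the large extensions of the two function fields, and this bijection preserves classes in $I$. Hence $\psi(f'f)=\psi(f')\psi(f)$.

\smallskip
\textbf{(b)} \emph{Vanishing over a smaller base.}
Let $T/S$ be a rank $r$ fibration with $\dim S<d$ dominating an object $X/B$ of type $\ell$, and let $L/\C(B)$ be large. The field $M$ of Proposition~\ref{prop:bounded} does not contain $L$. By Lemma~\ref{lem:neutral}, the generic fibre $F$ of $X/B$ is $L$-neutral, and no prime divisor on $T$ defines an $L$-divisor that is exceptional over $F$. By Lemma~\ref{lem:delta}(\ref{delta:2}), $\psi$ is therefore trivial on every isomorphism with source or target $X/B$.

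Suppose that $T/S$ also dominates $X'/B'$, and that the induced map $f\colon X\rat X'$ is admissible. Every prime divisor on $X'$ comes from $T$, so on the generic fibres $f^{-1}$ contracts no $L$-divisor. By symmetry, the generic fibre of $X'/B'$ is $L$-neutral and $f$ contracts no $L$-divisor. So $\psi(f)=1$, again by Lemma~\ref{lem:delta}(\ref{delta:2}).

\smallskip
\textbf{(c)} \emph{Relations.}
For a link or an isomorphism $\varphi$, we put $\Psi(\varphi)=\psi(\varphi)$ if $\varphi$ is admissible, and $\Psi(\varphi)=1$ otherwise. By Theorem~\ref{thm:sarkisov}, we have to check the trivial and the elementary relations.

Consider the elementary relation of a rank $3$ fibration $T/S$. If $\dim S<d$, then $\Psi$ is trivial on each of its links by (b). The same is true if the relation involves no object of type $\ell$. In the remaining case all its links are admissible by Lemma~\ref{lem:square}, and the relation is respected by (a).

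In a relation $\alpha\beta=\alpha'$ or $\varphi^{-1}=\varphi'$, either all maps are admissible or none is, so it is respected. Finally, consider a relation $\alpha\varphi\beta=\varphi'$. If $\varphi$ is admissible, then so are the other three maps, and we apply (a). If not, then $\varphi'$ is not admissible either, and we must show that $\Psi(\alpha)=\Psi(\beta)=1$. This is clear unless the source or the target of $\varphi$ is of type $\ell$. In that case the rank $2$ fibration $T/S$ giving $\varphi$ has $\dim S<d$ by Lemma~\ref{lem:square}, and the claim follows from (b).

\smallskip
\textbf{(d)} \emph{The formula.}
Let $f$ be as in the statement. By Proposition~\ref{prop:relative}, it is a composition of isomorphisms and of links coming from fibrations $T/S$ with $\dim S\geq d$. Applying Lemma~\ref{lem:square} to one link after the other, we see that all the factors are admissible. So $\Psi(f)=\psi(f)$. Severi--Brauer varieties are $L$-neutral for every $L$, so this is the stated product.
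\end{proof}

\subsection{Large splitting fields}

It remains to find the situation of \S\ref{subsec:SB} with $L/K$ large and with a rational total space. Let $W=(\p^1)^d$, with function field
\[
K=\C(s,b,z_1,\dots,z_{d-2}).
\]
Let $\omega\in\C$ be a primitive $(\ell-1)$-th root of unity, and let $g$ be the automorphism of $K$ that sends $s$ to $\omega s$ and fixes the other variables. It comes from an automorphism of $W$.

\begin{proposition}\label{prop:fields}
There are large extensions $L/K$, representing continuum many elements of $I$, each with a generator $\sigma$ of $\Gal(L/K)$, such that:
\begin{enumerate}
\item\label{fields:1} $g$ extends to an automorphism of $L$ satisfying \eqref{eq:g};
\item\label{fields:2} the Severi--Brauer variety $F(L,\sigma,b)$ is non-trivial, and its function field is purely transcendental over $\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t^\ell=b$. The field $K(t)$ is the function field of a second copy $W'$ of $(\p^1)^d$, which is a cyclic cover of $W$. We extend $g$ to $K(t)$ by $g(t)=t$, and we write $N$ for the norm from $K(t)$ to $K$. For $w\in K(t)^*$, put
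\[
\theta(w)=\prod_{j=0}^{\ell-2}g^j(w)^{\lambda^j},
\qquad\text{so that}\qquad
g(\theta(w))^\lambda=\theta(w)\,w^{\lambda^{\ell-1}-1}.
\]
Fix an integer $e>4\ell\gamma(n)$. Let $u\in\C[s,t,z_1,\dots,z_{d-2}]$ be a general polynomial of degree $e$ in each variable, and put
\[
a_0=\theta(s-1),\qquad a=\theta\bigl((s-1)N(u)\bigr)=a_0\,N(\theta(u)).
\]
The hypersurface $\Gamma'=\{u=0\}\subset W'$ is smooth and irreducible. Its $\ell(\ell-1)$ translates under $g$ and the covering group are distinct. So $\Gamma'$ is birational to its image $\Gamma\subset W$, and $a$ vanishes to order $1$ along $\Gamma$. Hence $L=K(\alpha)$, where $\alpha^\ell=a$, is a cyclic extension of degree $\ell$ which is ramified along $\Gamma$. We fix a primitive $\ell$-th root of unity $\eta\in\C$ and define $\sigma$ by $\sigma(\alpha)=\eta\alpha$.

\smallskip
\textbf{(a)} \emph{Proof of (\ref{fields:1}).}
As $\ell$ divides $\lambda^{\ell-1}-1$, the quotient $g(a)^\lambda/a$ is an $\ell$-th power in $K$. So $g$ extends to $L$, and any extension $\tilde g$ satisfies $\tilde g(\alpha)^\lambda\in\alpha K^*$. The quotient $\sigma(\tilde g\alpha)/\tilde g\alpha$ is thus an $\ell$-th root of unity whose $\lambda$-th power is $\eta$. This gives $\sigma^\lambda\tilde g(\alpha)=\eta\,\tilde g(\alpha)=\tilde g\sigma(\alpha)$, so $\tilde g\sigma\tilde g^{-1}=\sigma^\lambda$. Now $\tilde g^\ell$ is also an extension of $g$, and its $(\ell-1)$-th power is trivial because $\tilde g^{\ell-1}\in\Gal(L/K)$. So it satisfies \eqref{eq:g}.

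\smallskip
\textbf{(b)} \emph{Proof of (\ref{fields:2}).}
The Brauer class of $(L/K,\sigma,b)$ is the symbol $(a,b)_\eta$. The symbol is bimultiplicative, and it vanishes if and only if one entry is a norm from the Kummer extension given by the other \cite[\S4.7]{GS}. Since $a/a_0$ is a norm from $K(t)$, we have $(a,b)_\eta=(a_0,b)_\eta$. So $F(L,\sigma,b)\simeq F(L_0,\sigma_0,b)$, where $L_0=K(\alpha_0)$, $\alpha_0^\ell=a_0$ and $\sigma_0(\alpha_0)=\eta\alpha_0$.

The function $a_0\in\C(s)$ has a simple zero at $s=1$, so it is not an $\ell$-th power in the residue field of the $b$-adic valuation of $K$. This valuation is therefore inert in $L_0$. Hence $b$ is not a norm from $L_0$, and the Severi--Brauer variety is non-trivial. It is birational to the hypersurface
\[
N_{L_0/K}\bigl(w_0+w_1\alpha_0+\dots+w_{\ell-1}\alpha_0^{\ell-1}\bigr)=b
\]
in $\mathbb A^\ell_K$. The left hand side has coefficients in $\C(s)$, so we can eliminate $b$. The function field is $\C(s,z_1,\dots,z_{d-2},w_0,\dots,w_{\ell-1})$.

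\smallskip
\textbf{(c)} \emph{The extension is large.}
The pull-back of $\Gamma$ to $W'$ is a sum of $\ell$ smooth divisors, so $\Gamma$ has multiplicity at most $\ell$ at every point. Thus $(W,\frac1\ell\Gamma)$ is log canonical \cite[Proposition 9.5.13]{Laz}. Put $\Delta=\frac1{2\ell}\Gamma$. Exceptional divisors over the smooth variety $W$ have log discrepancy at least $2$. So every divisorial valuation $v$ of $K$ other than that of $\Gamma$ has log discrepancy $A(v)\geq1$ for the pair $(W,\Delta)$.

Let $\gamma$ be the covering genus of $L$. There is a smooth projective variety $Z$, fibred in curves $C$ of genus $\gamma$, with a generically finite morphism $\pi\colon Z\to W$ such that $K\subset L\subset\C(Z)$. The valuation of a prime divisor on $Z$ restricts on $K$ to $jv$, where $v$ is a divisorial valuation and $j\geq1$. The coefficient of this divisor in $K_Z-\pi^*(K_W+\Delta)$ is $jA(v)-1$, see the proof of \cite[Proposition 5.20]{KM}. If $v$ is the valuation of $\Gamma$, then $j\geq\ell$ and $A(v)=1-\frac1{2\ell}$. So all coefficients are non-negative.

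The divisor $\Gamma$ has degree at least $e$ in each variable. For a general fibre $C$ we obtain
\[
2\gamma-2=K_Z\cdot C\geq(K_W+\Delta)\cdot\pi_*C\geq\frac e{2\ell}-2 .
\]
Hence $\gamma\geq e/(4\ell)>\gamma(n)$.

\smallskip
\textbf{(d)} \emph{There are continuum many classes.}
The hypersurfaces $\Gamma'$ have ample canonical divisor, so two of them are birational only if they are isomorphic. Since $h^0(\Gamma',T_{W'}|_{\Gamma'})=3d<\dim|\Gamma'|$, their Kodaira--Spencer map is non-zero. So they represent continuum many birational classes as $u$ varies.

A divisorial valuation of $K$ whose residue field is not uniruled is given by a prime divisor on $W$, and only finitely many of these ramify in $L$. Their birational classes form a finite set, which contains the class of $\Gamma'$ and depends only on the class of $K\subset L$ in $I$. So we obtain continuum many elements of $I$.
\end{proof}

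\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
Let $L/K$ be one of the extensions of Proposition~\ref{prop:fields}, and let $F=F(L,\sigma,b)$. Choose a smooth projective variety with a morphism to $W$ whose generic fibre is $F$, and run an MMP over $W$ \cite[Corollary 1.3.3]{BCHM}. It ends with a Mori fibre space $X/B$ and a morphism $B\to W$. Since $F$ has Picard rank $1$, every contraction of $F$ is constant or an isomorphism. So $B\to W$ is birational and the generic fibre of $X/B$ is $F$. By Proposition~\ref{prop:fields}(\ref{fields:2}), $X/B$ is an object of type $\ell$ of $\BirMori(\p^n)$.

By Proposition~\ref{prop:fields}(\ref{fields:1}), the construction of \S\ref{subsec:SB} yields an element $f_h\in\Bir(X)$. It has order exactly $\ell-1$, because $h^{\ell-1}=\id$ and $h|_K=g$. Composing the morphism from the target $X$ to $W$ with the inverse of the automorphism given by $g$, we make $f_h$ a map over $W$. Proposition~\ref{prop:Psi} and Lemma~\ref{lem:value} give
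\[
\Psi(f_h)=\iota_L(\lambda).
\]
Conjugation by a birational map $\p^n\rat X$ turns $f_h$ into an element of order $\ell-1$ of $\Bir(\p^n)$. It has the same image under $\Psi$, since the target of $\Psi$ is abelian.

Let $J\subset I$ be the set of classes of the extensions of Proposition~\ref{prop:fields}; it has the cardinality of $\C$. The restriction of $\Psi$ to $\Bir(\p^n)$, followed by the projection onto $\bigoplus_J\Lambda$, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\ell\geq5$, and $m$ divides the order of $\Lambda$. Let $H$ be the subgroup of the abelianisation generated by the images of the cyclic subgroups in Theorem~\ref{thm:quotient}. It surjects onto $Q=\bigoplus_\C\Lambda$. It is killed by $\ell-1$, so it is a direct sum of finite cyclic groups by Pr\"ufer's theorem.

Let $p^j>1$ be a prime power dividing $m$. The $\F_p$-vector space $p^{j-1}H/p^jH$ surjects onto $p^{j-1}Q/p^jQ$, whose dimension is the continuum. So continuum many cyclic summands of $H$ have order divisible by $p^j$, and $H$ contains $\bigoplus_\C\Z/p^j\Z$. Taking the sum over the primary factors of $m$, we find that $H$ contains $\bigoplus_\C\Z/m\Z$.
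\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:retract}]
By Dirichlet's theorem, there is a prime $\ell\geq5$ with $\ell\equiv1+2m\pmod{2m^2}$. Then $m$ divides $(\ell-1)/2$, and $(\ell-1)/m$ is prime to $m$ because $m$ is odd. For $n\geq\ell+1$, Theorem~\ref{thm:quotient} gives a homomorphism $\Bir(\p^n)\to\Z/m\Z$ that sends an element $f$ of order $\ell-1$ to a generator. The element $f^{(\ell-1)/m}$ has order $m$ and is also sent to a generator, so the homomorphism has a section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SB}]
Write $F=F(L,\sigma,b)$ as in \S\ref{subsec:SB}. By Lemma~\ref{lem:delta}, $\delta_\chi$ is a homomorphism $\Bir_K(F)\to R^*/\mu$ which is trivial on $\Aut_K(F)$. By Dirichlet's unit theorem, $R^*/\mu$ is free of rank $(\ell-3)/2$. So it is enough to show that the image has finite index.

The ring $\Z[\Gal(L/K)]$ is the fibre product of $\Z$ and $R$ over $\F_\ell$. Hence every unit $\epsilon\in R^*$ with $\epsilon\equiv1\pmod{1-\zeta}$ is of the form $\sum_jc_j\zeta^j$, where $\sum_jc_j\sigma^j$ is a unit of the group ring and $\sum_jc_j=1$. The substitution $x_i\mapsto\prod_jx_{i+j}^{c_j}$ is then invertible, commutes with $\sigma$ and fixes $x_0\cdots x_{\ell-1}$. So it defines an automorphism $f$ of $U$ over $K$, and $f^*\xi=\epsilon\xi$. Lemma~\ref{lem:compute} applies with $c=(\zeta-1)/\epsilon$ and gives $\delta_\chi(f)=\epsilon^{-1}$. These units form a subgroup of finite index in $R^*$.
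\end{proof}

\end{document}
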